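# Tight Bounds for Counting Hamiltonian Cycles Modulo Every Prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** The matchings connectivity matrix $\mathbf M_k$ records which pairs of perfect matchings on $k$ points form one cycle. Curticapean, Lindzey and Nederlof (SODA 2018) used its rank to show, under SETH, that $O^*(6^{\mathrm{pw}})$ time is optimal for counting Hamiltonian cycles in graphs of pathwidth $\mathrm{pw}$. They asked for the optimal base modulo an odd prime $p$, where their lower bounds stay below $4.16$.

We give an exact formula for the rank of $\mathbf M_k$ over every field. We then count Hamiltonian cycles modulo $q$ in time $O^*(c_q^{\mathrm{pw}})$, where $c_3=3+2\cos(2\pi/9)$ and $c_q=4+2\cos(\pi/q)$ for all other odd prime powers $q$. These bases are optimal under the primal pathwidth SETH.

For exact counting and for every prime modulus we also prove a statement that needs no hypothesis: the optimal exponent for Hamiltonian cycles is an explicit multiple of the optimal exponent for #SAT parameterized by pathwidth. In particular, the base $6$ can be improved if and only if the base $2$ for #SAT can.

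## 1 Introduction

The information that a counting algorithm must carry across a separator is measured by the rank of a matrix, and this rank can drop modulo a prime. We determine the drop, and its effect on the running time, for the problem #HC of counting Hamiltonian cycles.

For even $k$, the rows and columns of the *matchings connectivity matrix* $\mathbf M_k$ are the perfect matchings on $k$ points. An entry is $1$ if the two matchings together form one cycle, and $0$ otherwise. Cygan, Kratsch and Nederlof [5] found that its rank modulo $2$ is $2^{k/2-1}$. They solved #HC modulo $2$ in time $O^*((2+\sqrt2)^{\mathrm{pw}})$, given a path decomposition of width $\mathrm{pw}$, and proved this base optimal under the Strong Exponential Time Hypothesis (SETH). Bodlaender et al. [2] solved #HC exactly in time $O^*(6^{\mathrm{pw}})$.

Curticapean, Lindzey and Nederlof [4] showed that rank growth $r^k$ excludes every base below $2+r$ under SETH. They proved $r=4$ over $\mathbb Q$, so that $6$ is optimal. Modulo odd primes they obtained lower bounds on $r$ between $1.979$ and $2.153$. They asked for the true growth rate and conjectured that it is matched by an algorithm. We know of no later progress on either question.

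Recent manuscripts report that ETH, and hence SETH for bounded clause width, is false; see [18] and the discussion in [12]. We do not use these results, but they make the choice of hypothesis important. We work with Lampis's *primal pathwidth SETH* (pw-SETH) [13]. It follows from SETH for unbounded clause width, which also suffices for the reduction in [4] and which [12] lists as not known to be ruled out.

### Our main results

Put
$$r_2=\sqrt2,\qquad r_3=1+2\cos\frac{2\pi}9,\qquad r_q=2+2\cos\frac\pi q\quad\text{for odd prime powers }q\ge5 .$$
For $m\ge2$ not divisible by $4$, let $c_m$ be the maximum of $2+r_q$ over the prime powers $q\mid m$. The modulus $0$ stands for exact counting, and $c_0=6$.

**Theorem 1.1.** *Fix $m\ge2$ with $4\nmid m$. Then #HC modulo $m$ can be solved deterministically in time $O^*(c_m^{\mathrm{pw}})$. Under randomized pw-SETH, it cannot be solved in time $O^*((c_m-\varepsilon)^{\mathrm{pw}})$ for any $\varepsilon>0$.*

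| modulus | lower bound from [4] | algorithm from [2] | Theorem 1.1 |
|---|---|---|---|
| $3$ | $3.979$ | $6$ | $4.532\ldots$ |
| $5$ | $4.152$ | $6$ | $5.618\ldots$ |
| $7$ | $4.153$ | $6$ | $5.801\ldots$ |
| $9$ | $3.979$ | $6$ | $5.879\ldots$ |
| prime $p\ge17$ | $3.984$ | $6$ | $4+2\cos(\pi/p)$ |

Our reductions go in both directions. Let $\eta_m$ be the infimum of all $\eta\geq 0$ such that #HC modulo $m$ can be solved in time $O^*(2^{\eta\cdot\mathrm{pw}})$. Define $\sigma_m$ in the same way for #SAT modulo $m$, given a path decomposition of the primal graph of a CNF formula.

**Theorem 1.2.** *If $m=0$ or $m$ is prime, then $\eta_m=\sigma_m\log_2c_m$. If $q$ is a power of an odd prime $p$, then $\sigma_p\log_2c_q\le\eta_q\le\sigma_q\log_2c_q$.*

This holds both for deterministic and for bounded-error algorithms. For $m=0$ it replaces SETH in the main theorem of [4] by the assumption $\sigma_0=1$, which is necessary as well as sufficient.

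The numbers $r_q$ are the growth rates of the rank, so Theorem 1.1 gives the base conjectured in [4].

**Theorem 1.3.** *If $q$ is $2$ or an odd prime power, then the rank of $\mathbf M_k$ modulo $q$ is $r_q^k$ up to factors polynomial in $k$.*

Over fields we determine the rank exactly.

**Theorem 1.4.** *Let $k=2h+2$, and put $\beta_i=\binom{2h}{h+i}$ for $i\in\mathbb Z$. For every prime $p\ge5$,*
$$\operatorname{rank}_p\mathbf M_k=\sum_{i\in p\mathbb Z}\left[\binom{\beta_i+1}2-\binom{\beta_{i+1}}2\right].$$
*The rank over $\mathbb Q$ is the term with $i=0$. Moreover, $\operatorname{rank}_3\mathbf M_k=a_{k-1}$, where $a_0=0$, $a_1=a_2=1$ and $a_n=3a_{n-1}-3a_{n-3}$.*

For $k=12$ this gives $3618$ modulo $3$, $9890$ modulo $5$, and $9933$ modulo larger primes. These agree with the computer calculations in [4, Lemma 3.1].

### Loop models and tilting modules

It is well known that a weight per cycle can be produced by letting strands carry a super vector space; see [16] in statistical physics and [19] for graph parameters. The spaces we use are tilting modules for $\mathrm{SL}_2$. We discard the summands whose traces vanish modulo a prime power. These are the tensor ideals behind the higher Verlinde categories [1, 3], and their description by $p$-adic traces is studied in [8].

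Equivalences with SAT at bounded width go back to Iwata and Yoshida [9] and Lampis [13]. We take the block encoding of assignments from [15]. The use of linear combinations of fingerprints, and the gadget that realizes them, come from [4].

### Proof techniques

**Theorems 1.3 and 1.4: the rank.** A surplus cycle should have weight $0=2+(-2)$. So color every cycle red, with weight $2$, or blue, with weight $-2$. Modulo $q$, a blue strand has effective dimension $2\cos(\pi/q)$, which gives the upper bound $2+2\cos(\pi/q)$.

The difficulty is the converse, since a graph cannot see the colors. It is false for $q=3$, where the cycle weight $3$ is cheaper. Our main tool, Lemma 3.3, proves it for all other odd prime powers: eight additional uncolored strands can simulate any number of color tests. For the exact rank, we identify the uncolored matchings with an eigenspace of a Casimir operator.

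**Theorems 1.1 and 1.2: the running time.** The algorithm multiplies transfer matrices and discards the irrelevant summands as they appear. Conversely, the relevant part of $b$ boundary vertices contains about $c_q^b$ copies of a single summand. We use the index of the copy as a register on which arbitrary matrices can act.

## 2 Preliminaries and notation

Throughout, $q$ is $2$ or an odd prime power, $p$ is the prime dividing it, and $R$ is the ring of $p$-adic integers. Constants may depend on $q$. Our algorithms need only finitely many elements of $R$, reduced modulo $q$.

The *rank modulo $q$* of a matrix is the least inner dimension of a factorization over $\mathbb Z/q$. The matrix $(q/p)I_N$ has rank $N$ modulo $q$, because its image needs $N$ generators.

**The hypothesis.** Randomized pw-SETH says that no bounded-error algorithm solves 3-SAT in time $O^*((2-\varepsilon)^{\mathrm{pw}})$ for any $\varepsilon>0$, given a path decomposition of the primal graph.

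**Diagrams.** A *diagram* on a finite set of points consists of strands that pair up the points, and possibly some closed loops. In a *dotted* diagram, strands and loops may carry dots. Those with a dot are *blue* and the others are *plain*. We take $R$-linear combinations of diagrams and glue them along points. For an undotted diagram $D$ without points, $\operatorname{ham}(D)$ is $1$ if $D$ is a single loop and $0$ otherwise. We extend $\operatorname{ham}$ linearly.

**Fingerprints and circuits.** A *gate* has input and output ports. It is a linear combination of *terms* $(d,D)$, where $d$ gives each port a state in $\{0,1,2\}$ and $D$ is a diagram on the ports in state $1$. Terms without dots and loops are the *fingerprints* of [4].

A *circuit* is a sequence of gates together with wires that pair every output with an input of a later gate, leaving no port free. Its *width* is the largest number of wires between an initial segment and the rest. Choose one term per gate so that the two ends of every wire have the same state. Gluing gives a diagram without points, weighted by the product of the coefficients. A circuit represents the sum over all such choices.

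A circuit is *anchored* if some wire has state $1$ in all terms at both of its ends. In an anchored undotted circuit, terms containing a closed loop can be deleted without changing $\operatorname{ham}$.

**Tilting modules.** Let $L=R^2$ be the natural module of the algebraic group $\mathrm{SL}_2$ over $R$. A *tilting module* is a direct summand of a finite direct sum of tensor powers of $L$. Maps between tilting modules are always $\mathrm{SL}_2$-equivariant. The character $\chi_Y(x)$ is the trace of $\operatorname{diag}(x,x^{-1})$ on $Y$. We write $[j]=(x^j-x^{-j})/(x-x^{-1})$.

**Fact 2.1** (Donkin; see [10, Chapter II.E] and [20]). *Every tilting module is a direct sum, with unique multiplicities, of self-dual indecomposable modules $T(0)=R$, $T(1)=L$, $T(2),\dots$. If $n+1=\sum_{i\le l}d_ip^i$ in base $p$, with $d_l\neq0$, then*
$$\chi_{T(n)}=[d_lp^l]\prod_{i<l,\ d_i\ne0}\bigl(x^{d_ip^i}+x^{-d_ip^i}\bigr).$$

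If $n+1$ has only one nonzero digit, then $\chi_{T(n)}=[n+1]$. In that case $T(n)$ is absolutely irreducible in characteristic zero, so its endomorphisms are the scalars in $R$.

Let $Q>1$ be a power of $p$, and put $s=Q/p$ and $\xi=e^{\pi\mathrm i/Q}$. Call a tilting module *negligible* if all its summands $T(n)$ have $n+1\ge Q$.

**Lemma 2.2.** *Let $Y$ be a tilting module with $\chi_Y=\sum_{j\geq1} m_j[j]$.*

*(a) $Y$ is negligible if and only if $\chi_Y(\xi)=0$. Hence tensor products with a negligible module are negligible. The non-negligible summands of any $Y$ have total dimension $O(\chi_Y(\xi))$.*

*(b) If $Y$ is negligible, every composite $X\to Y\to X$ has trace in $QR$.*

*(c) Let $u\in\{s,2s,\dots,(p-1)s\}$ and $T=T(u-1)$. The multiplicity of $T$ in $Y$ is the rank modulo $p$ of the composition pairing $\operatorname{Hom}(Y,T)\times\operatorname{Hom}(T,Y)\to R$. It equals*
$$\sum_{j\equiv u\ (2Q)}m_j-\sum_{j\equiv-u\ (2Q)}m_j=\frac2Q\sum_{t=1}^{Q-1}\sin\frac{\pi t}Q\,\sin\frac{\pi tu}Q\;\chi_Y(\xi^t).\tag{1}$$

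*Proof.* (a) If $n+1\ge Q$, then $Q\mid d_lp^l$, so $\chi_{T(n)}(\xi^t)=0$ for $0<t<Q$. For the finitely many other $n$, the character is a sum of terms $[j]$ with $j=d_lp^l\pm\dots\pm d_0$ and $0<j<Q$. Each of these is positive at $\xi$.

(b) For $n+1\ge Q$, comparing highest weights shows that $T(n)$ is a summand of $T(Q-1)\otimes L^{\otimes(n+1-Q)}$. So the trace in question is that of an endomorphism of some $T(Q-1)\otimes Y'$. Its partial trace over $Y'$ is a scalar on $T(Q-1)$, which has dimension $Q$.

(c) If a composite $T\to T(n)\to T$ is a unit, then $T$ is a summand of $T(n)$. This proves the first claim. The two sides of (1) agree by orthogonality of sines. They are additive in $Y$, and the right side vanishes on negligible modules. For $Y=T(n)$ with $n+1<Q$, the left side is $m_u$. Every $j$ with $m_j\ne0$ has the same $p$-adic valuation as $n+1$. Thus $m_u\neq0$ forces $s\mid n+1$, and then $\chi_Y=[n+1]$ and $n+1=u$. ∎

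**Three linear models.** Let $U$ be the hyperbolic plane with isotropic basis $e_+,e_-$ and trivial $\mathrm{SL}_2$-action. The algebraic group $\mathrm O(U)$ is generated by the torus $e_\pm\mapsto y^{\pm1}e_\pm$ and the reflection $\tau\colon e_+\leftrightarrow e_-$. We fix the following data, where $K$ is a group acting on $V$.

| $q$ | $V$ | $\delta$ | $Q$ | $K$ |
|---|---|---|---|---|
| $2$ | $L$ | $-2$ | $4$ | trivial |
| $3$ | $T(2)=\operatorname{Sym}^2L$ | $3$ | $9$ | $\{\pm1\}$ |
| $\ge5$ | $U\oplus L$ | $0$ | $q$ | $\mathrm O(U)$ |

Let $W=R\oplus V\oplus R$, with summands corresponding to the states $0,1,2$. In each case
$$\delta\equiv0\pmod q,\qquad\chi_V(\xi)=r_q,\qquad\chi_W(\xi)=c_q .$$
Put $S=T(s-1)$. For $q\le3$ this is $V$, with its $K$-action. For $q\ge5$ we regard $S$ as a summand of $L^{\otimes(s-1)}\subseteq V^{\otimes(s-1)}$.

Grade all modules by the action of $-1\in\mathrm{SL}_2$, and introduce a sign whenever two odd tensor factors are exchanged. Under this rule, $V$ has a nondegenerate symmetric invariant form and superdimension $\delta$. The standard action of Brauer diagrams [14] therefore assigns to each diagram $D$ with inputs and outputs a $K\times\mathrm{SL}_2$-map $F(D)$ between tensor powers of $V$. It respects gluing and disjoint union, and a closed loop contributes the factor $\delta$.

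We use dots only for $q\ge5$, where a dot acts as the projection onto $L$. A blue loop then has value $-2$ and a plain loop has value $0$. Under $F$, gates become maps between tensor powers of $W$, and circuits become scalars.

**Fact 2.3.** *Every $K\times\mathrm{SL}_2$-map between tensor powers of $W$ is $F$ of a gate, which may be dotted if $q\ge5$.*

*Proof.* After dualizing and splitting $W$ into its summands, the claim is that the tensor invariants of $\mathrm{Sp}_2$, $\mathrm O_3$ and $\mathrm O_2$ are spanned by perfect matchings. For $q=3$ we use that $K\times\mathrm{SL}_2$ maps onto $\mathrm O(V)$. Over $\overline{\mathbb F}_p$, with $p$ odd in the orthogonal cases, this is the first fundamental theorem of De Concini and Procesi [6]. The invariants over $R$ form a saturated submodule, so Nakayama's lemma gives the claim. ∎

**Fact 2.4.** *If $Y$ is negligible, every composite $V\to Y\to V$ vanishes modulo $q$.*

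*Proof.* For $q\le3$ the composite is a scalar $\lambda$, and $q\lambda\in q^2R$ by Lemma 2.2(b). For $q\ge5$ its only components are scalars $R\to R$ and $L\to L$. Apply Lemma 2.2(b) to each, using that $2$ is a unit. ∎

## 3 The asymptotic rank of the matchings connectivity matrix

This section proves Theorem 1.3 and the case $p=3$ of Theorem 1.4.

### 3.1 The upper bound, and the moduli 2 and 3

**Proposition 3.1.** *We have $\operatorname{rank}_q\mathbf M_k=O(r_q^k)$. For $q\le3$, the rank is the multiplicity of $V$ in $V^{\otimes(k-1)}$.*

*Proof.* Single out one of the $k$ points. A matching then defines a map $V\to V^{\otimes(k-1)}$ and a map in the opposite direction. If two matchings form $c$ cycles, their composite is $\delta^{c-1}\mathrm{id}_V$. Modulo $q$, this scalar is their entry in $\mathbf M_k$.

By Fact 2.4 we may delete the negligible summands of $V^{\otimes(k-1)}$. Taking a fixed diagonal entry of the composite now factors $\mathbf M_k$ through dimension $O(r_q^k)$, by Lemma 2.2(a).

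For $q\le3$, all maps between $V$ and $V^{\otimes(k-1)}$ commute with $K$, since $k$ is even. So the matchings span them, by Fact 2.3. Apply Lemma 2.2(c) with $u=s$. ∎

For $q=2$, formula (1) recovers the value $2^{k/2-1}$ of [5]. For $q=3$, it shows that the multiplicity of $V$ in $V^{\otimes n}$ is
$$a_n=\frac49\sum_{t\in\{1,2,4\}}\sin\frac{\pi t}9\,\sin\frac{\pi t}3\,\Bigl(1+2\cos\frac{2\pi t}9\Bigr)^n=\Theta(r_3^n).$$
The three bases are the roots of $z^3-3z^2+3$, which gives the recurrence in Theorem 1.4. Its initial values follow from the characters $[1]$, $[3]$ and $[3]^2=[5]+[3]+[1]$.

### 3.2 Removing the dots

Let $q\ge5$, and write $D\simeq D'$ if $F(D)=F(D')$. Let $I^\bullet$ be a single blue strand. Let $A_j$ be the signed sum, over all permutations $\pi$ of $\{1,\dots,j\}$, of the matchings that join each point $i$ to the point $\pi(i)'$. Let $A_j^\bullet$ be the same sum with all strands blue. We call $A_2^\bullet$ the *box*. We need two relations.

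**(B)** *The three blue matchings on four points sum to zero under $F$.* Indeed, on $L\otimes L$ they act as the identity, as minus the ordinary flip, and as $-2$ times the projection onto $\Lambda^2L$. Consequently, if all strands of $D$ are blue and $u,v$ are two of its points, then
$$(1+(u\,v))\,D\simeq-\,D_{uv}\otimes I^\bullet .\tag{2}$$
Here $(u\,v)$ exchanges the two points, $D_{uv}$ is obtained by joining them, and the new strand $I^\bullet$ has ends $u,v$.

**(R)** *$A_3^\bullet$ is equivalent to an integer combination of matchings with at most two blue strands.* Indeed, $A_3$ vanishes on $U^{\otimes3}$, because $\dim U=2$. The projection onto $U$ is a plain strand minus a blue strand. Expanding the three projections gives the claim.

Put $z_a=A_2^\bullet\otimes(I^\bullet)^{\otimes a}$, which lives on $4+2a$ points.

**Lemma 3.2.**

*(a) $24\,(I^\bullet)^{\otimes3}$ is equivalent to an integer combination of matchings with at most two blue strands.*

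*(b) There is a $\mathbb Z[\frac12]$-combination $\Gamma$ of undotted diagrams with $8$ inputs and $10$ outputs such that $\Gamma z_2\simeq z_3$.*

*(c) There is an integer combination $\zeta$ of undotted matchings on $8$ points such that $\operatorname{ham}(\zeta\cup D)=F(z_2\cup D)$ for every undotted diagram $D$ on these points.*

*Proof.* Joining $j$ to $j'$ in $A_j^\bullet$ gives $-(j+1)A_{j-1}^\bullet$. Indeed, the permutations fixing $j$ contribute $-2A^\bullet_{j-1}$, and the others contribute $-(j-1)A^\bullet_{j-1}$.

(a) Apply (2) to $A_3^\bullet$ for the three pairs $(i,i')$. The result is $(-1)^3(-4)(-3)(-2)(I^\bullet)^{\otimes3}$. Thus $24(I^\bullet)^{\otimes3}$ is equivalent to a sum of eight copies of $A_3^\bullet$ with permuted points. Now use (R).

(b) Apply (2) to $A_2^\bullet\otimes A_3^\bullet$ for three disjoint pairs. The first is $(3,3')$ in $A_3^\bullet$. The other two pair the points $1',2'$ of $A_2^\bullet$ with the points $1,2$ of $A_3^\bullet$. Joining these pairs gives the composite $-4A_2^\bullet A_2^\bullet\simeq-8A_2^\bullet$. Hence $8z_3$ is equivalent to a sum of copies of $A_2^\bullet\otimes A_3^\bullet$ with permuted points.

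By (R), this is an integer combination of expressions consisting of a box and three strands, at most two of them blue. Each such expression arises by gluing an undotted diagram to $z_2$, up to a factor $-\frac12$ for each unused blue strand of $z_2$, which we close into a loop.

(c) Call a function $\phi$ on the matchings of $2a$ points *balanced* if it sums to zero over the three ways of matching any four points, with the other edges fixed. We claim that every balanced $\phi$ satisfies
$$\mathbf M_{2a}\,\phi=(-1)^{a-1}(a-1)!\;\phi .$$
This is clear for $a=1$. For $a>1$, fix a matching $M$ and an edge $uv\in M$. Every matching that forms one cycle with $M$ arises exactly once as follows. Take a matching $M'$ that forms one cycle with $M-uv$, and replace one of its $a-1$ edges $xy$ by $\{xu,yv\}$ or by $\{xv,yu\}$. The two values of $\phi$ sum to $-\phi(M'+uv)$. The claim follows by induction, applied to the balanced function $M'\mapsto\phi(M'+uv)$.

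Now let $\phi(M)=F(z_2\cup M)$. It is balanced by (B), so $\mathbf M_8\phi=-6\phi$. Each value has the form $(-2)^c-(-2)^{c'}$ with $c,c'\ge1$, and is therefore divisible by $6$. Put $\zeta=-\frac16\sum_M\phi(M)M$. The required identity holds when $D$ is a matching. If $D$ contains a closed loop, both sides are zero. ∎

The box is what avoids division by $3$ in (b) and (c). We say that a gate *contains a box* if it is obtained by gluing a box to a dotted gate with four more ports.

**Lemma 3.3** (Dot removal). *Let $\mathcal C$ be a dotted circuit whose last gate contains a box. There is an anchored undotted circuit $\mathcal C'$ with $\operatorname{ham}(\mathcal C')=F(\mathcal C)$. It has a new first gate $\zeta$, and eight new wires in state $1$ run from each gate to the next. Each gate of $\mathcal C$ is replaced by one gate, independently of the contents of the other gates.*

*Proof.* In each term of each gate, cut out a short segment around every dot outside the box. Pass the eight new wires through one copy of $\Gamma$ per segment. Of its ten outputs, the two that belong to the last strand of $z_3$ are glued in place of the segment, and the other eight continue. In the last gate, finally, glue the first four wires in place of the box, close the other two pairs with plain strands, and multiply by $\frac14$.

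Suppose for the moment that the first gate is $z_2$. By Lemma 3.2(b), each copy of $\Gamma$ supplies one blue segment and leaves $z_2$ on the eight wires. At the end, $z_2$ supplies the box and two blue loops of total value $4$. So this circuit has $F$-value $F(\mathcal C)$. Only its first gate has dots. By Lemma 3.2(c), replacing that gate by $\zeta$ gives a circuit with $\operatorname{ham}$-value $F(\mathcal C)$. ∎

### 3.3 Many copies of one summand

**Lemma 3.4.** *For every $q$ and all large $b$, the module $W^{\otimes b}$ has a $K\times\mathrm{SL}_2$-summand $S\otimes R^N$ with $N\ge c_q^b/b^{O(1)}$. For $q\ge5$ and large even $b$, the module $V^{\otimes b}$ has one with $N\ge r_q^b/b^{O(1)}$.*

*Proof.* Let $q\ge5$ and $\rho=2\cos(\pi/q)$. Apply (1) with $u=s$ to $L^{\otimes j}$, for even $j$. Since $s$ is odd, the terms $t=1$ and $t=Q-1$ are equal and positive, and they dominate the others. So $S$ has multiplicity $\Omega(\rho^j)$.

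For even $i$, the $K$-invariants of $U^{\otimes i}$ are the $\tau$-fixed vectors of weight zero. They form a direct summand of dimension at least $\frac12\binom i{i/2}$. The module $V^{\otimes b}$ has $\binom bj$ summands $U^{\otimes(b-j)}\otimes L^{\otimes j}$. The second claim follows by choosing the even $j$ that maximizes $\binom bj2^{b-j}\rho^j$.

For $q\le3$, Section 3.1 gives the same bound for odd tensor powers of $V$. In all cases $W^{\otimes b}$ has $\binom bj2^{b-j}$ summands $V^{\otimes j}$. Choosing the best $j$ of the appropriate parity proves the first claim. ∎

The module $S$ is self-dual and has character $[s]$. So it has a nondegenerate invariant form $S\otimes S\to R$, symmetric under our sign rule. We call this form the *cap*, and its dual $R\to S\otimes S$ the *cup*. A single closed loop made of these cups and caps evaluates to the superdimension of $S$. This is $\delta$ for $q\le3$, and $s$ for $q\ge5$.

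**Lemma 3.5.** *For $q\ge5$, the cap is realized by a gate that contains a box.*

*Proof.* If $s>1$, then $s\geq 3$, and $S\subseteq L^{\otimes(s-1)}$ consists of symmetric tensors. A box on its first two factors acts as the identity plus the ordinary flip, that is, as $2$. Compose half of this box with any gate realizing the cap.

If $s=1$, then $p\ge5$ and the cap is the scalar $1$. Joining $1$ to $1'$ and $2$ to $2'$ in the box gives $6$, which is a unit. Divide by it. ∎

*Proof of Theorem 1.3.* Only the lower bound for $q\ge5$ remains. Lemma 3.4 gives maps $\iota_i\colon S\to V^{\otimes b}$ and $\pi_j\colon V^{\otimes b}\to S$ for $i,j\le N$, such that $\pi_j\iota_i$ is the identity if $i=j$ and zero otherwise.

Consider a circuit with three gates. The first realizes the cup followed by $\iota_i\otimes\mathrm{id}_S$, the second realizes $\pi_j\otimes\mathrm{id}_S$, and the third is the gate of Lemma 3.5. Its $F$-value is $s$ if $i=j$, and $0$ otherwise.

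Apply Lemma 3.3 and cut after the gate that depends on $i$. The cut has $k=b+(s-1)+8$ wires, all in state $1$. After deleting terms with closed loops, each side is a combination of matchings on these wires. One side depends only on $i$ and the other only on $j$. Hence $P\,\mathbf M_k\,P'=sI_N$ for some matrices $P,P'$ over $R$. Since $s=q/p$, we get $\operatorname{rank}_q\mathbf M_k\ge N\geq r_q^k/k^{O(1)}$. ∎

## 4 The exact rank over prime fields

Let $q=p\ge5$, $k=2h+2$ and $n=k-1$.

### 4.1 Relating the rank to a multiplicity

On $V^{\otimes n}$, let $X_{ij}$ be the diagram that exchanges the positions $i$ and $j$. Let $E_{ij}$ be the diagram that joins them and creates a new plain strand between them. Put
$$C=\sum_{i<j}(X_{ij}-E_{ij})-h .$$
The $K$-invariants $Z\subseteq V^{\otimes n}$ form a tilting summand preserved by $C$. Fitting's lemma gives $Z=Z^0\oplus Z^1$, where $C$ is nilpotent modulo $p$ on $Z^0$ and invertible on $Z^1$.

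**Lemma 4.1.** *The rank of $\mathbf M_k$ modulo $p$ is the multiplicity of $L$ in $Z^0$.*

*Proof.* By Fact 2.3, $H=\operatorname{Hom}(L,Z)$ is spanned by the dotted matchings on $\{0,\dots,n\}$ whose strand at the input point $0$ is blue. Let $H_a$ be the span of those with at most $a$ further blue strands, and put $H_{-1}=0$. Since $24$ is a unit, Lemma 3.2(a) gives $H=H_2$.

We claim that $C$ acts on $H_a/H_{a-1}$ as $-a^2$. Let $M$ have exactly $a$ further blue strands. For a plain strand $uv$ and any other position $i$, we have
$$X_{iu}M=E_{iv}M,\qquad X_{iv}M=E_{iu}M,\qquad (X_{uv}-E_{uv})M=M .$$
So the pairs that meet one of the $h-a$ plain strands contribute $(h-a)M$ in total.

If $i,j$ are among the $2a+1$ blue positions, then $E_{ij}M\in H_{a-1}$, and $X_{ij}$ acts as minus the ordinary flip. By Schur–Weyl duality, the sum of all flips acts on $\operatorname{Hom}(L,L^{\otimes(2a+1)})$ as the content sum of the partition $(a+1,a)$, which is $a^2-a$. The total is $(h-a)-(a^2-a)-h=-a^2$, as claimed.

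Thus $C$ kills $H_0$, and $(C+1)(C+4)$ maps $H$ into $H_0$. The latter operator is invertible on $Z^0$, so $H_0=\operatorname{Hom}(L,Z^0)$. By the mirror argument, $\operatorname{Hom}(Z^0,L)$ is also spanned by the matchings with no further blue strand. The composition pairing on these two spanning sets is $\mathbf M_k$. Apply Lemma 2.2(c) with $u=2$. ∎

### 4.2 Computing the multiplicity

By (1), we only need the character of $Z^0$. Since $Z$ and $C$ are defined over $\mathbb Q$, we may compute their eigenspaces over $\mathbb C$. The Lie superalgebra $\mathfrak{osp}(V)=\mathfrak{osp}(2|2)\cong\mathfrak{sl}(2|1)$ acts on $V^{\otimes n}$. We use the following standard facts, where $y$ records the weight under the torus of $K$.

**Fact 4.2** ([7, 11]). *For $u\in\mathbb Z$ and $j\ge1$, the Kac module $\Delta(u,j)$ has character $y^u[j]\,(y+y^{-1}+x+x^{-1})$. The quadratic Casimir element acts on it as a fixed multiple of $u^2-j^2$. If $u\ne\pm j$, then $\Delta(u,j)$ is simple, and it is projective among finite-dimensional weight modules. We have $V=\Delta(0,1)$, and its positive tensor powers are filtered by Kac modules.*

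Suitably scaled, the Casimir element acts on $V^{\otimes n}$ as $n\gamma+\sum_{i<j}(X_{ij}-E_{ij})$, where $\gamma$ is its value on $V$. It kills the invariant vector in $V\otimes V$, so $\gamma=-\frac12$. Hence $C$ acts on $\Delta(u,j)$ as
$$\tfrac12(1+u^2-j^2).\tag{3}$$

*Proof of Theorem 1.4 for $p\ge5$.* The multiplicity of $\Delta(u,j)$ in $V^{\otimes n}$ is the coefficient of $y^u[j]$ in $(y+y^{-1}+x+x^{-1})^{2h}$. It vanishes unless $u+j$ is odd. So $V^{\otimes n}$ is a direct sum of simple Kac modules, and the eigenvalues (3) are integers.

The coefficient of $y^0x^{2i}$ in that power is $\beta_i^2$. For $j=2i+1$, write the isotypic component of $\Delta(0,j)$ as $\Delta(0,j)\otimes J_j$. Then
$$\dim J_j=\beta_i^2-\beta_{i+1}^2.\tag{4}$$

Next we determine the action of the reflection $\tau$. It exchanges the isotypic components of $\Delta(u,j)$ and $\Delta(-u,j)$. By Schur's lemma, it acts on $\Delta(0,j)\otimes J_j$ as a product $\tau'\otimes\tau_j$ of two involutions.

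As an $\mathfrak{sl}_2$-module, $\Delta(0,j)$ consists of $[j+1]+[j-1]$ in weight $0$ and one copy of $[j]$ in each of the weights $\pm1$. Each eigenspace of $\tau'$ therefore contains one copy of $[j]$. Each is also a module for the $\tau$-fixed subalgebra $\mathfrak{osp}(1|2)$, whose odd part generates $\mathfrak{sl}_2$. For $j>1$, an eigenspace cannot consist of $[j]$ alone, since the odd part would then act as zero. So we may normalize $\tau'$ to be $+1$ on $[j+1]$ and $-1$ on $[j-1]$. For $j=1$ the latter space is zero.

Taking the trace of $\tau\cdot\operatorname{diag}(x,x^{-1})$ on $V^{\otimes n}$ gives
$$(x+x^{-1})^n=\sum_j\operatorname{tr}(\tau_j)\,([j+1]-[j-1])=\sum_j\operatorname{tr}(\tau_j)\,(x^j+x^{-j}).$$
Hence $\operatorname{tr}(\tau_{2i+1})=\beta_i+\beta_{i+1}$. Let $\mu_j^\pm$ be the dimensions of the two eigenspaces of $\tau_j$, and put $f(i)=\binom{\beta_i+1}2-\binom{\beta_{i+1}}2$. With (4) and $\beta_{-i}=\beta_i$, we obtain
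$$\mu^+_{2i+1}=f(i),\qquad\mu^-_{2i+1}=-f(-i-1).$$

By Lemma 4.1 and (1), the rank counts the terms $[j]$ of $\chi_{Z^0}$ with $j\equiv2\pmod{2p}$ positively, and those with $j\equiv-2\pmod{2p}$ negatively. Only Kac modules with $|u|\le1$ have vectors of weight $0$. They contribute to $Z^0$ exactly when $p$ divides (3).

For $u=\pm1$, the contribution is a multiple of $[j]$ with $j^2\equiv2\pmod p$, and it is not counted. For $u=0$, we need $j\equiv\pm1\pmod{2p}$, and the contribution is $\mu_j^+[j+1]+\mu_j^-[j-1]$. Therefore
$$\operatorname{rank}_p\mathbf M_k=\sum_{j\equiv1\ (2p)}\mu_j^+-\sum_{j\equiv-1\ (2p)}\mu_j^-=\sum_{i\in p\mathbb Z}f(i).$$
Taking $p$ large gives the rank $f(0)$ over $\mathbb Q$. ∎

## 5 The algorithm

We now solve #HC modulo $q$ in time $O^*(c_q^{\mathrm{pw}})$.

Let $u$ be a vertex of $G$ with neighbors $v_1,\dots,v_d$. The number of Hamiltonian cycles is the sum over $i$ of the number of Hamiltonian $u$–$v_i$ paths in $G-\{uv_1,\dots,uv_i\}$. So it suffices to count Hamiltonian paths between two given vertices $u$ and $v$.

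**Lemma 5.1.** *Let $w=\mathrm{pw}+3$. In polynomial time we can list the factors of a composite*
$$V\longrightarrow W^{\otimes w}\xrightarrow{\ g_1\ }\cdots\xrightarrow{\ g_\ell\ }W^{\otimes w}\longrightarrow V\tag{5}$$
*that equals $\lambda\cdot\mathrm{id}_V$, where $\lambda$ is congruent modulo $q$ to the number of Hamiltonian $u$–$v$ paths. Each $g_i$ applies a map from a fixed finite set to two adjacent factors. The outer maps include or project onto $V$ in one factor and state $0$ in all others.*

*Proof.* Add $u$ and $v$ to all bags. Each vertex of the current bag gets a factor $W$, whose state is its current degree. Unused factors have state $0$. The factor of $u$ starts in state $1$ and carries the input strand.

For each edge, apply the sum of the identity and the terms that raise the states of both endpoints by one. Such a term has exactly one port in state $1$ at each endpoint, and we join these two ports. To forget a vertex, map state $2$ to state $0$ and kill the other states. At the end, forget all vertices except $v$, whose factor gives the output. Insert exchanges to make all operations act on adjacent factors.

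The resulting diagrams correspond to the spanning subgraphs that consist of a $u$–$v$ path and $c\ge0$ disjoint cycles. Each contributes $\delta^c\,\mathrm{id}_V$, and $\delta\equiv0\pmod q$. ∎

We evaluate (5) with a moving window, in the manner of White's density matrix renormalization [21].

For each of the finitely many non-negligible $T(n)$, fix a decomposition of $T(n)\otimes W$ into indecomposables. Let $Y_0=R$, and let $Y_{i+1}$ be the sum of the non-negligible summands in the resulting decomposition of $Y_i\otimes W$. By Lemma 2.2(a), $Y_i$ is a summand of $W^{\otimes i}$ with negligible complement, and $\dim Y_i=O(c_q^i)$.

The inclusion $Y_{i+1}\to Y_i\otimes W$ and the corresponding projection are block diagonal, with blocks from a fixed finite set. Define $Y'_{j+1}\subseteq W\otimes Y'_j$ in the same way.

Starting from a basis vector of $V$, the algorithm maintains a vector, with entries modulo $q$, in
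$$Y_i\otimes W\otimes W\otimes Y'_j,\qquad i+j=w-2 .$$
This space has dimension $O(c_q^w)$. An operation on the two exposed factors is applied directly. To move the window to the right, apply the inclusion $Y'_j\to W\otimes Y'_{j-1}$ and the projection $Y_i\otimes W\to Y_{i+1}$. Moving left is symmetric. The outer maps of (5) are handled one factor at a time, using the same projections and inclusions. There are polynomially many steps, each taking time $O^*(c_q^w)$.

Each projection discards a negligible summand of the current space. It therefore changes the overall map $V\to V$ by a composite through a negligible module, which vanishes modulo $q$ by Fact 2.4. So the algorithm computes $\lambda$ modulo $q$.

## 6 The reductions

Both reductions use blocks of a constant size $b$, which tends to infinity at the end. For exact counting we use the third model of Section 2, which is also defined over $\mathbb Z$.

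### 6.1 From Hamiltonian cycles to satisfying assignments

**Lemma 6.1.** *We have $\eta_q\le\sigma_q\log_2c_q$ and $\eta_0\le\sigma_0\log_26$.*

*Proof.* Pad (5) with unused factors and group the factors into $\lceil w/b\rceil$ blocks of size $b$. For the modulus $q$, project every block onto $Y_b$ after every step. By Fact 2.4 this preserves $\lambda$ modulo $q$, and each block now has dimension $N=O(c_q^b)$. For exact counting, work over $\mathbb Z$ and keep $N=6^b$. Then $\lambda$ is the exact count, because $\delta=0$.

In both cases we must evaluate a product of matrices that act on at most two blocks each and have bounded integer entries. The initial and final vectors are tensor products over the blocks, so we can treat their factors as such matrices too.

Encode the basis index of each block by $\lceil\log_2N\rceil$ Boolean variables, and keep one variable for a running sign. Each matrix introduces fresh variables for the sign and for the blocks it touches, as well as $O_b(1)$ auxiliary variables. A CNF formula of size $O_b(1)$ updates the sign. We choose it so that, for given old and new indices, the number of valid settings of the auxiliary variables is the absolute value of the matrix entry.

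The product is then the difference of the model counts for the two final signs. Both formulas come with path decompositions of width $\lceil w/b\rceil\lceil\log_2N\rceil+O_b(1)$. Letting $b\to\infty$ proves the lemma. ∎

### 6.2 Gadgets

Let $B$ be a set of vertices in a graph, and let $(d,M)$ be a fingerprint on $B$. A *partial solution* for $(d,M)$ is a disjoint union of paths whose ends are paired by $M$, in which each $v\in B$ has degree $d(v)$ and all other vertices have degree $2$.

**Fact 6.2** (Fingerprint gadget [4, Lemma 5.5 and its proof]). *Let $a,a'\in B$. Let integers $m_f\geq0$ be given for the fingerprints $f$ on $B$, such that at least two are nonzero, and $m_f\ne0$ only if $f$ matches $a$ with $a'$. One can construct a graph on $O(|B|\sum_fm_f)$ vertices, in time polynomial in this bound, that has exactly $m_f$ partial solutions for every $f$. It contains $B$ as an independent set, and it has a path decomposition of width $|B|+O(1)$ with $B$ in every bag.*

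**Lemma 6.3.** *Fix $g$. Let $\mathcal C$ be an anchored undotted circuit of width $w$ with coefficients in $\mathbb Z/m$, in which every gate has between $1$ and $g$ ports. In time polynomial in $m$ and the size of $\mathcal C$, we can construct a graph whose number of Hamiltonian cycles is $\operatorname{ham}(\mathcal C)$ modulo $m$, together with a path decomposition of width $w+O(g)$.*

*Proof.* Delete all terms with closed loops, and cut the anchoring wire. Make one vertex for each of its two ends and one for each other wire. If there are $\ell$ gates, add vertices $a_0,\dots,a_\ell$, and add the strand $a_{i-1}a_i$ to every term of gate $i$. Join $a_0$ and $a_\ell$ to the two ends of the cut wire by paths of length two. This reroutes the anchoring strand through all gates and does not change $\operatorname{ham}$.

Read a state $d$ as degree $d$ at an output and as degree $2-d$ at an input. Replace gate $i$ by the gadget of Fact 6.2. For every fingerprint containing $a_{i-1}a_i$, we use the representative of its coefficient in $\{1,\dots,m\}$.

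A Hamiltonian cycle restricts to a partial solution in each gadget. Conversely, partial solutions combine to a Hamiltonian cycle exactly when their states agree along the wires and their strands form one loop. This gives the count.

Concatenate the decompositions of the gadgets. Add to each bag the wires that bypass the current gate and the six vertices of the two connecting paths. This gives the required width. ∎

### 6.3 From satisfying assignments to Hamiltonian cycles

**Lemma 6.4.** *We have $\eta_q\ge\sigma_p\log_2c_q$ and $\eta_0\ge\sigma_0\log_26$.*

*Proof.* Let $\varphi$ be a CNF formula with a path decomposition of width $w$, and let $\#\varphi$ be its number of satisfying assignments. Use $w+1$ bits for the current bag and one flag bit, all initially $0$. Apply the following operations along the decomposition.

- To introduce a variable, map $|0\rangle$ to $|0\rangle+|1\rangle$ on its bit.
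- To forget a variable, map both values of its bit to $|0\rangle$.
- To check a clause, which lies within some bag, replace the flag by its disjunction with each literal in turn. Then apply $|0\rangle\langle1|$ to the flag.

Thus $\#\varphi=\langle0|B_\ell\cdots B_1|0\rangle$, where each $B_i$ acts on at most two bits.

Fix the summand $S\otimes R^N$ of $W^{\otimes b}$ from Lemma 3.4. Take an even number $t\le(w+2)/\lfloor\log_2N\rfloor+2$ of blocks of $b$ wires, enough to store all bits in their factors $R^N$. Tensor each $B_i$ with the identity on the factors $S$, and extend it by zero on the complementary summands. By Fact 2.3, the result is realized by a gate on at most two blocks.

At the start, create the blocks in the pairs $(1,2),(3,4),\dots,(t-1,t)$, using the cup on $S\otimes S$ and setting all bits to $0$. At the end, remove them in the pairs $(2,3),\dots,(t,1)$, testing that all bits are $0$ and applying the cap. The last cap is a separate gate. For $q\ge5$ it is the gate of Lemma 3.5.

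The factors $S$ form one closed loop, independently of the bits. So this circuit $\mathcal C$ satisfies
$$F(\mathcal C)=\delta\cdot\#\varphi\quad(q\le3),\qquad F(\mathcal C)=\frac qp\cdot\#\varphi\quad(q\ge5).$$

For $q\le3$, the circuit is undotted, and the wires into its last gate anchor it. Every resulting diagram has at least one loop, so $\operatorname{ham}(\mathcal C)\equiv F(\mathcal C)/\delta=\#\varphi\pmod q$. For $q\ge5$, Lemma 3.3 gives an anchored undotted circuit with $\operatorname{ham}$-value $(q/p)\,\#\varphi$. In both cases the value modulo $q$ determines $\#\varphi$ modulo $p$.

All gates come from a finite set that depends only on $q$ and $b$. Lemma 6.3 therefore produces, in polynomial time, a graph with a path decomposition of width
$$\frac b{\lfloor\log_2N\rfloor}\,w+O_b(1).$$
Since $N\ge c_q^b/b^{O(1)}$, letting $b\to\infty$ gives $\sigma_p\le\eta_q/\log_2c_q$.

For exact counting, carry out the construction for $q\geq5$ over $\mathbb Q$, with $S=\mathbb Q$. Fact 2.3 and Lemmas 3.2, 3.3 and 3.5 hold there too. For even $j$, the trivial module occurs in $L^{\otimes j}$ with multiplicity $\binom j{j/2}/(j/2+1)$. So the proof of Lemma 3.4 gives $N\ge6^b/b^{O(1)}$.

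We obtain a circuit with $\operatorname{ham}$-value $\#\varphi$ whose gates come from a finite set with rational coefficients. If $\varphi$ has $n$ variables, apply Lemma 6.3 for the first $n+1$ primes that divide no denominator. These primes are polynomially bounded, and Chinese remaindering recovers $\#\varphi$. ∎

### 6.4 Putting things together

Theorem 1.2 follows from Lemmas 6.1 and 6.4, whose reductions are deterministic.

*Proof of Theorem 1.1.* For the upper bound, run the algorithm of Section 5 for each maximal prime power dividing $m$, and combine the results.

For the lower bound, choose a prime power $q=p^e$ dividing $m$ with $c_q=c_m$. Then $\eta_m\ge\eta_q\ge\sigma_p\log_2c_m$. It remains to see that randomized pw-SETH implies $\sigma_p=1$.

Give the $n$ variables of a formula independent random weights in $\{1,\dots,2n\}$. If the formula is satisfiable, then with probability at least $\frac12$ some total weight is attained by exactly one satisfying assignment [17]. A prescribed total can be enforced by a binary counter that is updated whenever a variable is forgotten. Each update involves $O(\log n)$ variables, so it has a CNF formula of polynomial size. The counter is determined by the assignment and increases the width by $O(\log n)$, which costs a polynomial factor.

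Counting modulo $p$ for every possible total thus decides satisfiability with one-sided error. So $\sigma_p<1$ would refute randomized pw-SETH. ∎

## 7 Conclusions

We have determined the rank of $\mathbf M_k$ over every field and, under pw-SETH, the optimal base for #HC modulo every integer not divisible by $4$.

We have not settled the moduli $2^e$ with $e\ge2$. The algorithm of Section 5 still works with $V=U\oplus L$ and $Q=2^e$, if one reads off the diagonal entry at $e_+$ and uses Lemma 2.2(b) in place of Fact 2.4. This gives the base $4+2\cos(\pi/2^e)$, so every fixed modulus admits a base below $6$.

However, the rank formula for odd prime powers does not extend to $4$. Squaring a factorization of $\mathbf M_k$ modulo $2$ entrywise gives one modulo $4$. Hence $\operatorname{rank}_4\mathbf M_k\le2^{k-2}$, far below $(2+\sqrt2)^k$.

It also remains open whether the bases $c_m$ can be achieved for treewidth, where the tables of two subtrees have to be joined.
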